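\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}

\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathrm M}
\newcommand{\CC}{\mathrm C}
\newcommand{\JS}{\mathcal Z}
\newcommand{\K}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\bF}{\mathbf F}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}

\title{Nuclear dimension of crossed products by arbitrary actions of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a local approximation theorem for the crossed product of a C*-algebra of finite nuclear dimension by an arbitrary action of a finite group. We deduce that $\dn(A\rtimes_\alpha G)\le \dn(A)+2$ for every C*-algebra $A$ and every action $\alpha$ of a finite, or locally finite, group $G$. No Rokhlin-type property, outerness, or simplicity is assumed.
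\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Regularity properties of C*-algebras are usually transferred to crossed products by means of a freeness hypothesis on the action. This paper shows that, for finite groups, finite nuclear dimension needs no such hypothesis. We begin with the definition.

\begin{definition}(\cite[Definition 2.1]{WZ})
A C*-algebra $A$ has \emph{nuclear dimension at most $n$} if its identity map is a point-norm limit of maps $\sum_{i=0}^n\varphi_i\circ\psi_i$, where each $\psi_i$ is a completely positive contraction from $A$ to a finite dimensional C*-algebra and each $\varphi_i$ is a completely positive contractive order zero map back to $A$.
\end{definition}

Extending work of Osaka and Phillips \cite{OP}, Santiago proved that if an action $\alpha$ of a finite group $G$ on $A$ has the Rokhlin property, then $A\rtimes_\alpha G$ is locally approximated by matrix algebras over hereditary subalgebras of $A$ (\cite[Theorem 2]{San}). One of the resulting permanence properties is $\dn(A\rtimes_\alpha G)\le\dn(A)$ (\cite[Theorem 3(iv)]{San}). This was extended to Rokhlin actions of compact groups; see \cite{Gar,BS}. For actions of Rokhlin dimension $d$, Hirshberg, Winter, and Zacharias obtained the bound $(d+1)(\dn(A)+1)-1$ (\cite{HWZ}; see also \cite{GHS,AGG}). For general actions of finite groups, the question whether the crossed product can have infinite nuclear dimension is recorded as open in \cite{Gef}, where it is shown that this does happen for compact groups. The case of a separable, simple, unital, stably finite algebra is covered by the recent preprints \cite{OA1,OA3}.

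We prove that
\[
\dn(A\rtimes_\alpha G)\le \dn(A)+2
\]
for all $A$, all finite $G$, and all $\alpha$ (Theorem \ref{thm: permanence}). If $A$ is separable and $\dn(A)<\infty$, the term $\dn(A)$ can be replaced by the largest dimension of a commutative quotient of a hereditary subalgebra of $A$. Some increase is unavoidable, since Blackadar's symmetry of the CAR algebra \cite{Bla} has a crossed product that is not AF. The optimal additive constant is therefore $1$ or $2$. We do not determine which, and we do not know whether the bound $\max(1,\dn(A))$ holds.

The proof relies on two recent theorems about the Jiang--Su algebra, taken from the preprints \cite{OA1,OA2} and stated in Theorem \ref{thm: quoted}. They are applied away from the elementary subquotients of $A$. The main work is to treat those subquotients, which may form an infinite family, with a fixed number of order zero maps. The idea of using Lin's theorem on almost commuting matrices to economize on order zero maps is due to Brake and Winter \cite{BW}; see \cite{GT,EFS} for later work on extensions. The construction of central sequences from hereditary subalgebras follows Robert and Tikuisis \cite{RT}, and the role of characters of central sequence algebras was identified by Kirchberg and R\o rdam \cite{KR}.

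Section 2 collects the tools. In Section 3 we introduce cells, which take the place of Rokhlin elements. We show that a cell absorbs any finer approximation, and that enough cells exist. Section 4 proves a commutation result for averages of order zero maps. These are combined in Section 5 to give the local approximation theorem (Theorem \ref{thm: local}). Section 6 contains the bounds for crossed products, fixed point algebras, and Fell bundles.

\section{Preliminary definitions and results}

\subsection{Ultraproducts and order zero maps}
Fix a free ultrafilter $\omega$ on $\N$. We write $\prod_\omega D_m$ for an ultraproduct and $D_\omega$ for an ultrapower. An \emph{order zero map} is always completely positive and contractive. If its domain is unital, it has the form $\varphi=\varphi(1)\pi$ for a \emph{supporting} *-homomorphism $\pi$ into the bidual that commutes with $\varphi(1)$, and one puts $f(\varphi)=f(\varphi(1))\pi$ (\cite{WZ0}). Order zero maps with finite dimensional domain lift along surjections. Consequently, asymptotically order zero maps on a fixed finite dimensional algebra can be perturbed to order zero maps (\cite{Lor}). We say that a map commutes with a set if its range does.

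The contractions with square zero are the elements $\varphi(e_{12})$, where $\varphi$ is an order zero map on $\M_2$. We will use the following observation.
\begin{itemize}
\item[$(*)$] If a unital C*-algebra $D$ acts on a Hilbert space and all its square-zero elements annihilate a vector $\xi$, then $D$ acts on $\overline{D\xi}$ through a commutative quotient.
\end{itemize}
Indeed, the square-zero elements are permuted by unitary conjugation, so they annihilate $D\xi$. They also lift from quotients, and every noncommutative C*-algebra contains a nonzero one.

A \emph{matrix cone} in $\prod_\omega D_m$ is a map $\mu\colon\prod_\omega N_m\to\prod_\omega D_m$ induced by order zero maps $\mu_m\colon N_m\to D_m$, where each $N_m$ is finite dimensional.

\begin{lemma}\label{lem: cones}
Let $\mu$ and $\mu'$ be matrix cones in $\prod_\omega D_m$.
\begin{itemize}
\item[(i)] If a positive contraction $q$ commutes with $\mu$, then $q\mu$ is a matrix cone.
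\item[(ii)] If $H_m\subseteq D_m$ are hereditary subalgebras and $\mu(1)\in\prod_\omega H_m$, then $\mu$ is a matrix cone in $\prod_\omega H_m$.
\item[(iii)] If $\mu(1)\mu'(1)=0$, then $(x,x')\mapsto\mu(x)+\mu'(x')$ is a matrix cone.
\end{itemize}
\end{lemma}
\begin{proof}
Write $\mu_m=s_m\pi_m$, where $s_m=\mu_m(1)$.

(i) Represent $q$ by positive contractions $q_m$. As $q$ commutes with the whole range of the matrix cone $\mu^{1/2}$, the commutators $[q_m,\mu_m^{1/2}(u)]$ tend to zero along $\omega$, uniformly in the unitary $u\in N_m$. The positive contraction $a_m=\int\mu_m^{1/2}(u)q_m\mu_m^{1/2}(u)^*\,du$ commutes with $\pi_m$. The order zero maps $a_m\pi_m$ take values in $D_m$ and induce $q\mu$.

(ii) Choose positive contractions $k_m\in H_m$ such that $x_m=k_ms_m^{1/2}$ satisfies $\|x_m-s_m^{1/2}\|\to0$. By \cite[Proposition 1]{RS}, if $\|s_m-x_m^*x_m\|<\eta_m$, then there is $y_m\in D_m$ with $y_m^*y_m=(s_m-\eta_m)_+$, $y_my_m^*\le x_mx_m^*$, and $\|y_m-x_m\|$ at most a universal multiple of $\eta_m^{1/2}$. Take $\eta_m\to0$. The maps $y_m\pi_m(\cdot)y_m^*$ have order zero, take values in $H_m$, and induce $\mu$.

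(iii) Represent $\mu(1)$ and $\mu'(1)$ by orthogonal positive sequences and apply (ii).
\end{proof}

\begin{definition}
Let $D$ be unital and let $\bF\subseteq D_\omega$ be a self-adjoint set containing $1$. A positive contraction $h\in D_\omega$ is \emph{$\bF$-elementary} if it commutes with $\bF$ and $h\bF$ is contained in the range of a matrix cone.
\end{definition}

\begin{lemma}\label{lem: elementary}
Let $h$ be $\bF$-elementary and put $S=\CC^*(\bF)$. There are a matrix cone $\varphi\colon\cF\to D_\omega$ and a completely positive contraction $\Theta\colon D_\omega\to\cF$ such that $\Psi(a)=\Theta(ha)$ satisfies
\begin{gather*}
\varphi(\Psi(a))=ha,\qquad \Psi(ab)=\Theta(a)\Psi(b)=\Psi(a)\Theta(b),\\
\Psi(a)\Psi(b)=\Psi(1)\Psi(ab),\qquad a\varphi(\Psi(b)x)=\varphi(\Psi(ab)x),
\end{gather*}
for $a,b\in S$ and $x\in\cF$. If $\mu$ is a matrix cone with range in $S$, then $\Psi\circ\mu$ is a matrix cone in $\cF$.
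\end{lemma}
\begin{proof}
Let $\varphi=(\varphi_m)$ be a matrix cone on $\cF=\prod_\omega\cF_m$ whose range contains $h\bF$. Discarding summands on which $\varphi_m$ vanishes and rescaling the others does not shrink the range. So we may assume that $\varphi_m$ has norm one on each simple summand.

For each summand choose a representation of $D$ with a unit vector $\xi$ fixed by $\varphi_m(e_{11})$, and consider the projection onto the span of the vectors $\varphi_m(e_{i1})\xi$. Taking direct sums gives a *-homomorphism $\rho_m$ from $D$ to a finite direct sum $B_m$ of type I factors, and a projection $q_m\in B_m$ commuting with $\rho_m\circ\varphi_m$. The map $x\mapsto q_m\rho_m(\varphi_m(x))$ identifies $\cF_m$ with $q_mB_mq_m$. Let $\Theta$ be induced by $q_m\rho_m(\cdot)q_m$. Then $\Theta\circ\varphi$ is the identity, and $\varphi(\cF)$ lies in the multiplicative domain of $\Theta$.

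Put $e=\Theta(h)$, so that $h=\varphi(e)$. Let $S_0$ be the closed self-adjoint subspace of those $a$ that commute with $h$ and satisfy $ha\in\varphi(\cF)$. For $a\in S_0$ we have $\Psi(a)=e\Theta(a)=\Theta(a)e$ and $a\varphi(e)=\varphi(\Theta(a)e)$. Multiplying representing sequences on the right by the supporting homomorphisms gives
\[
a\varphi(ex)=\varphi(\Theta(a)ex),\qquad x\in\cF.
\]
Taking $x=\Theta(b)$ shows that $S_0$ is an algebra, so $S\subseteq S_0$. The stated identities follow. Finally, $h\mu$ is a matrix cone with range in $\varphi(\cF)$, so its image under $(\rho_m)$ commutes with $(q_m)$. Now apply (i) and (ii) of Lemma \ref{lem: cones}.
\end{proof}

\subsection{Nuclear dimension}
We use the permanence properties in \cite[Section 2]{WZ}. Nuclear dimension does not increase under passage to quotients, hereditary subalgebras, unitizations, stabilizations, or inductive limits, and its finiteness passes to extensions. For separable $A$, put
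\[
d(A)=\sup\{\dim X:\ \CC_0(X)\text{ is a nonzero quotient of a hereditary subalgebra of }A\},
\]
with $\sup\emptyset=0$. Then $d(A)\le\dn(A)$. Also $d(\widetilde A)=d(A)$, because adjoining a point to a nonempty separable metrizable space does not change its dimension.

\begin{lemma}\label{lem: dimnuc}
Let $D$ be separable with $\dn(D)\le N$.
\begin{itemize}
\item[(i)] If $D$ is unital, then $1$ is a sum of $N+1$ $D$-elementary elements of $D_\omega$.
\item[(ii)] If $D$ has no characters, $a\in D$ is a positive contraction, and $\eta>0$, then there are order zero maps $\theta_1,\dots,\theta_{2N+2}\colon\M_2\to D$ with $a\le\eta+\sum_l\theta_l(1)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The inclusion $D\to D_\omega$ is a sum of $N+1$ completely positive maps $\Phi_i$, each with range in that of a matrix cone. By Arveson's Radon--Nikodym theorem \cite[Theorem 1.4.2]{Arv}, a completely positive summand of a unital representation is that representation multiplied by an element of its commutant. Hence $\Phi_i(a)=\Phi_i(1)a=a\Phi_i(1)$.

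(ii) Apply (i) and Lemma \ref{lem: elementary} to $\widetilde D$ to write $a=\sum_i\varphi_i(\Psi_i(a))$. An order zero functional is a multiple of a character. So $\Psi_i(a)$ vanishes in the ultraproduct of the abelian summands, and we may omit those summands. The remaining ones are mapped into $D$. It remains to note that for $k\ge2$ there are two *-homomorphisms $\M_2\to\M_k$ whose values at $1$ add up to at least $1$.
\end{proof}

\subsection{The Jiang--Su algebra}
The Jiang--Su algebra $\JS$ is a unital inductive limit of prime dimension drop algebras, each of which has unital representations of all large dimensions. Hence $\JS$ embeds unitally in $\prod_\omega\M_{L_m}$ whenever $L_m\to\infty$. Since $\JS\cong\JS^{\otimes\infty}$, every positive contraction in a separable $\JS$-stable algebra $W$ is a limit of elements $\zeta(1)$ with $\zeta\colon\JS\to W$ of order zero.

\begin{theorem}\label{thm: quoted}
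\begin{itemize}
\item[(i)] (\cite{OA1}) If $D$ is separable and nuclear, then $\dn(D\otimes\JS)\le1$.
\item[(ii)] (\cite{OA2}) A nonzero separable unital C*-algebra $D$ is $\JS$-stable if and only if $D_\omega\cap D'$ has no characters.
\end{itemize}
\end{theorem}

\begin{lemma}\label{lem: gluing}
Let $W_1$, $W_2$, and $D$ be separable subalgebras of a unital C*-algebra. Suppose that $W_1$ and $W_2$ are $\JS$-stable, and that $D$ contains $1$ and $W_2$ and commutes with $W_1$. Then $\overline{\mathrm{span}}(W_1D)+W_2$ is a $\JS$-stable C*-algebra. In particular, finitely many commuting order zero maps on $\JS$ generate a $\JS$-stable C*-algebra.
\end{lemma}
\begin{proof}
The algebra is an extension of a quotient of $W_2$ by a quotient of $W_1\otimes_{\max}D$. Quotients and extensions of separable $\JS$-stable algebras are $\JS$-stable (\cite[Sections 3 and 4]{TW}).
\end{proof}

\begin{lemma}\label{lem: fixed}
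Let $\alpha$ be an action of a finite group $G$ on a nonzero unital C*-algebra $W$. Let $\varphi_{b,l}\colon\M_2\to W$, for $b\in\N$ and $1\le l\le\ell$, be order zero maps with $\sum_l\varphi_{b,l}(1)\ge\frac12$ for all $b$. Suppose that $\alpha_g\circ\varphi_{b,l}$ and $\alpha_{g'}\circ\varphi_{b',l'}$ commute whenever $b\ne b'$. Then $\JS$ embeds unitally in $W^G$.
\end{lemma}
\begin{proof}
Let $U$ be the universal unital $G$-C*-algebra generated by $\ell$ order zero maps $\varphi_l$ on $\M_2$ with $\sum_l\varphi_l(1)\ge\frac12$. It has no characters. Put $q=|G|$ and $D=(U^{\otimes q})^G$, using maximal tensor products and the diagonal action. There are unital *-homomorphisms from $D^{\otimes\infty}$ to $W^G$, and from $D$ to the central sequence algebra of $D^{\otimes\infty}$. By Theorem \ref{thm: quoted}(ii), it suffices to show that $D$ has no characters.

Suppose that it has one. Extend it to a state of $U^{\otimes q}$, with GNS vector $\xi$. Then $D\xi=\C\xi$. By $(*)$ we can successively choose square-zero elements $x_j$ in the $j$-th tensor factor so that $x_1\cdots x_q\xi\ne0$. Put $x_0=1$ and $x_I=\prod_{j\in I}x_j$. Consider the sum of $\alpha_{g_1}(x_1)\cdots\alpha_{g_q}(x_q)$ over all tuples $(g_0,\dots,g_q)$ of distinct elements of $G$ with $g_0=1$. This sum is empty. M\"obius inversion over partitions turns this fact into the polarized Cayley--Hamilton identity
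\[
\sum_{\mathcal P}\Big(\prod_{I\in\mathcal P}(-1)^{|I|-1}(|I|-1)!\Big)\,x_{I_0}\prod_{I\in\mathcal P,\ I\ne I_0}\ \sum_{g\in G}\alpha_g(x_I)=0.
\]
Here $\mathcal P$ runs over the partitions of $\{0,\dots,q\}$, and $I_0$ is the block containing $0$. Applying the identity to $\xi$ gives $x_1\cdots x_q\xi=\sum_Ic_Ix_I\xi$, with scalars $c_I$ indexed by the proper subsets of $\{1,\dots,q\}$. Choose $I$ minimal with $c_I\ne0$ and multiply by $\prod_{j\notin I}x_j$. We get $0=c_Ix_1\cdots x_q\xi$, a contradiction.
\end{proof}

\section{Cells}

In this section $A$ is separable and unital, $N=\dn(A)<\infty$, $n=d(A)$, and $C=A\rtimes_\alpha G$ for an action $\alpha$ of a finite group $G$. An \emph{internal set} is a set $\bF=\prod_\omega F_m\subseteq C_\omega$, where each $F_m$ is a compact self-adjoint set of contractions containing $1$. We write $\bF_A=\prod_\omega(F_m\cap A)$.

\begin{definition}\label{def: cell}
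Let $D$ be a unital $G$-C*-algebra, let $F\subseteq D\rtimes G$ be a compact set of contractions, and let $\delta>0$. A \emph{$\delta$-cell over $F$} consists of positive contractions $t\in D$ and $y_0,\dots,y_n\in D\rtimes G$, and order zero maps
\[
\zeta\colon\M_{L+1}\oplus\M_L\to D,\qquad \nu\colon\M_3\to D,\qquad \mu_i\colon N_i\to D\rtimes G\quad(0\le i\le n),
\]
where $L\ge1/\delta$ and each $N_i$ is finite dimensional. With $w=\min(1,2-2\zeta(1))$, the following relations must hold up to $\delta$ in norm, uniformly on unit balls:
\begin{itemize}
\item[(a)] $t$, $\zeta$, and $\nu$ commute with $F$, $t$ commutes with $\zeta$, and $\nu(e_{11})=\zeta(1)$;
\item[(b)] $t$ and $y_i$ commute with each other and with $\mu_i$, and $\mu_i(1)y_i=y_i$;
\item[(c)] for each $c\in F$ and each $i$ there is a contraction $x\in N_i$ with $\mu_i(1)wc=\mu_i(x)=wc\mu_i(1)$;
\item[(d)] $wt=w(y_0+\dots+y_n)$.
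\end{itemize}
The \emph{data} of the cell are $t$, the $y_i$, and the images of the unit balls under $\zeta$, $\nu$, and the $\mu_i$. A \emph{chain} over $F$ is a finite list of cells, each over the union of $F$ and the data of its predecessors.

For $D=A$, the ultraproduct of $\delta_m$-cells over $F_m$, with $\delta_m\to0$, is called a \emph{cell over} $\prod_\omega F_m$. It satisfies (a)--(d) exactly.
\end{definition}

The next proposition says that a cell can be added to a finer approximation without increasing the number of order zero maps.

\begin{proposition}\label{prop: absorption}
Consider a cell over $\bF$, and let $\bF'$ be an internal set containing $\bF$ and the data of the cell. If $h$ is $\bF'$-elementary, $0\le\lambda\le1$, and $0\le i\le n$, then
\[
h'=w\big(\lambda y_i+(1-\lambda t)h\big)
\]
is $\bF$-elementary.
\end{proposition}
\begin{proof}
Write $\mu=\mu_i\colon\cN\to C_\omega$, $s=\mu(1)$, $y=\lambda y_i$, $b=1-\lambda t$, and $v=wb$. For $c\in\bF$ let $x_c$ be as in (c). Then
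\[
svc=vcs=b\mu(x_c),\qquad ywc=wcy=y\mu(x_c).
\]
Hence $h'$ is positive and commutes with $\bF$. It is a contraction by (d). Let $\varphi$, $\Theta$, $\Psi$, and $\cF=\prod_\omega\cF_m$ be given by Lemma \ref{lem: elementary} for $h$ and $\bF'$. Then
\[
h'c=y\mu(x_c)+\varphi(\Psi(vc)).
\]
The map $\kappa=\Psi(b\mu(\cdot))$ is a matrix cone in $\cF$. The element $e=\Psi(by)$ commutes with $\kappa$, and satisfies $0\le e\le\kappa(1)$ and $e\Psi(1-s)=0$.

We claim that there is a projection $P\in\cF$, commuting with $\kappa$, such that
\begin{equation}\label{eq: P}
Pe=e,\qquad P\Psi(1-s)=0.
\end{equation}
Let $\kappa$ be induced by order zero maps $\kappa_m$ with supporting homomorphisms $\pi_m$, and put $\pi=(\pi_m)$. The commutator $[e,\pi(x)]$ lies in $\overline{\kappa(1)\cF}$ and is annihilated by $\kappa(1)$, so it is zero. By averaging over unitary groups, $e$ is represented by a sequence in the relative commutants of $\pi_m$ in $\pi_m(1)\cF_m\pi_m(1)$. So is $\kappa(1)$.

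Lin's theorem \cite{Lin} states that almost commuting self-adjoint contractions in a matrix algebra are close to commuting self-adjoint elements, uniformly in the size of the matrices. Thus $e$ and $\kappa(1)$ are represented by exactly commuting self-adjoint elements $e_m$ and $k_m$ of these relative commutants. Let $(f_m)$ represent $\Psi(1-s)$, and choose $\eta_m\to0$ with $\|e_mf_m\|/\eta_m\to0$ along $\omega$. The spectral projections of $e_m$ for $(\eta_m,\infty)$ define the required $P$.

By \eqref{eq: P} and Lemma \ref{lem: elementary},
\[
\Psi(vc)P=\Psi(vcs)P=\kappa(x_c)P=P\Psi(svc)=P\Psi(vc).
\]
Put $p=\varphi(\kappa(1)P)$. For $x\in\cN$ we have
\[
\mu(x)p=\varphi(\Psi(\mu(x)bs)P)=\varphi(\kappa(x)P).
\]
Taking adjoints shows that $p$ commutes with $\mu$. So $\frac12(y+p)\mu$ is a matrix cone, and
\begin{equation}\label{eq: split}
h'c=(y+p)\mu(x_c)+\varphi\big((1-P)\Psi(vc)\big).
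\end{equation}

Put $r=(1-P)\Psi(v)\ge0$. Then $p\varphi(r)=0$, since $\varphi$ has order zero. Also
\[
y\varphi(r)=\varphi(\Psi(wby)(1-P))=\varphi(\Theta(w)e(1-P))=0.
\]
Take spectral projections of a sequence representing $r$, with thresholds tending slowly to zero as above. This gives a projection $Q\in\cF$ with $Qr=r$ and $(y+p)\varphi(Q)=0$. The element $(1-P)\Psi(vc)=r\Theta(c)=\Theta(c)r$ lies in $Q\cF Q$. By \eqref{eq: split} and Lemma \ref{lem: cones}(iii), the set $h'\bF$ lies in the range of one matrix cone on $\cN\oplus Q\cF Q$.
\end{proof}

We now construct cells, starting inside an ideal of compact operators.

\begin{lemma}\label{lem: fibre}
Let $D$ be a separable unital nuclear $G$-C*-algebra, and let $I$ be an invariant ideal that is a finite direct sum of algebras of compact operators. Let $F\subseteq D\rtimes G$ and $E\subseteq I$ be compact, let $\delta>0$, and let $L\in\N$. There are a projection $p\in I$, a positive contraction $k\in I$, and order zero maps $\zeta\colon\M_{L+1}\oplus\M_L\to I$ and $\nu\colon\M_3\to I$ such that, with $w=\min(1,2-2\zeta(1))$:
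\begin{itemize}
\item[(i)] $kp=p$, $wk=wp=pw$, $\nu(e_{11})=\zeta(1)$, and $k$ commutes with $\zeta$;
\item[(ii)] $k$, $w$, $\zeta$, and $\nu$ commute with $F$ up to $\delta$, and $\|(1-k)h\|<\delta$ for $h\in E$.
\end{itemize}
\end{lemma}
\begin{proof}
The $G$-orbits of summands of $I$ can be treated separately. Fix a summand $\K(H)$, with stabilizer $G_0$. Let $D_1\subseteq\mathrm B(H)$ be generated by the image of $D$ and by unitaries implementing the action of $G_0$. It is a quotient of a twisted crossed product of $D$ by $G_0$, so it is nuclear. Summing translates over coset representatives of $G/G_0$ gives a *-homomorphism $\K(H)\to I$. This homomorphism carries elements that almost commute with a suitable compact subset of $D_1$ to elements that almost commute with $F$. We may therefore assume that $G$ is trivial, $D=D_1$, $I=\K(H)$, and $1\in F=F^*$. If $\dim H<\infty$, take $p=k=1$ and $\zeta=\nu=0$.

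Suppose that $\dim H=\infty$. By the Choi--Effros theorem there is a unital completely positive map $\Lambda\colon D\to D$ that vanishes on $I$ and satisfies $\Lambda(c)-c\in I$ for all $c$. Choose a finite rank positive contraction $a$ that almost commutes with $F$ and acts as a unit on a large finite rank projection. Let $q$ be its spectral projection for $(0,1)$. Then $q\Lambda(c)q$ is as close as we wish to $qcq$ for $c\in F\cdot F$.

A unital completely positive map from $D$ to a matrix algebra that vanishes on $\K(H)$ is a pointwise limit of compressions by a weakly null sequence of isometries (\cite[Lemma II.5.2]{Dav}). Hence there are isometries $V_1,\dots,V_{3L+2}\colon qH\to H$ with $V_j^*cV_j\approx qcq$ for $c\in F\cdot F$, whose ranges are orthogonal to each other and to $aH$. Let $V_0$ be the inclusion of $qH$. For a fixed positive $g\in\CC_0(0,1)$ and $X=V_jg(a)^{1/2}$, expanding $(cX-Xc)^*(cX-Xc)$ shows that $X$ almost commutes with $F$. So do the operators $V_ig(a)V_j^*$.

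We use two continuous functions $z,\kappa\colon[0,1]\to[0,1]$, fixed in advance. The function $z$ is supported in $(0,\frac12)$ and equals $1$ on $[\frac18,\frac38]$. The function $\kappa$ equals $0$ on $[0,\frac18]$ and $1$ on $[\frac14,1]$. Put
\begin{align*}
k&=\kappa(a)+\sum_{j=1}^LV_j\kappa(a)\kappa(1-a)V_j^*,\\
p&=1_{[1/4,1]}(a)+\sum_{j=1}^LV_j1_{[1/4,3/4]}(a)V_j^*,\\
\zeta(x\oplus x')&=\sum_{i,j=0}^Lx_{ij}V_iz(a)V_j^*+\sum_{i,j=1}^Lx'_{ij}V_iz(1-a)V_j^*.
\end{align*}
Identify the sum of the ranges of all the $V_j$ with $\C^3\otimes\C^{L+1}\otimes qH$, and put $\nu(x)=x\otimes\zeta(1)$. Since $z(a)\kappa(1-a)=z(a)$, the element $k$ commutes with $\zeta$. Since $\zeta(1)$ acts as a unit on $k-p$, we have $w(k-p)=0$. The other assertions follow directly from the construction.
\end{proof}

\begin{proposition}\label{prop: cells}
For $\beta$ in a finite set, let $J_\beta$ be an ideal of $A$, and let $p_\beta\in A/J_\beta$ be a projection with $p_\beta(A/J_\beta)p_\beta\cong\CC(X_\beta)$. Let $h_\beta\in A$ be a contraction whose image lies in the ideal generated by $p_\beta$. For every compact set of contractions $F\subseteq C$ and every $\delta>0$, there is a chain of $n+1$ $\delta$-cells over $F$ whose elements $t_0,\dots,t_n$ satisfy
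\[
\|(1-t_0)\cdots(1-t_n)h_\beta+J_\beta\|<\delta\qquad\text{for all }\beta.
\]
\end{proposition}
\begin{proof}
We may assume that the family of triples $(J_\beta,p_\beta,h_\beta)$ is $G$-invariant. It suffices to obtain the estimates with a fixed multiple of $\delta$. Fix $L\ge1/\delta$.

\emph{Step 1: a bundle over a space of dimension at most $n$.}
Put $E=A_\omega\cap A'$ and $B=\CC^*(A,E)$. For fixed $\beta$, let a bar denote the quotient map $A_\omega\to(A/J_\beta)_\omega$, and let $I_\beta\subseteq A/J_\beta$ be the ideal generated by $p_\beta$. Define a unital *-homomorphism
\[
\lambda_\beta\colon E\to\CC(X_\beta)_\omega,\qquad \lambda_\beta(f)=p_\beta\bar f.
\]
It is surjective. Indeed, by the Dauns--Hofmann theorem a bounded sequence in $\CC(X_\beta)$ defines a sequence of central multipliers of $I_\beta$. Multiplying it by a quasicentral approximate unit of $I_\beta$ gives a central sequence in $A/J_\beta$. This lifts to a central sequence in $A$, by means of a quasicentral approximate unit of $J_\beta$.

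Let $\Omega_\beta$ be the compact set of characters of $E$ that factor through $\lambda_\beta$. It is homeomorphic to a closed subset of the Stone--\v Cech compactification of $\N\times X_\beta$, so $\dim\Omega_\beta\le\dim X_\beta\le n$. By the sum theorem, the $G$-space $\Omega=\bigcup_\beta\Omega_\beta$ has dimension at most $n$. So does $Y=\Omega/G$, because continuous open finite-to-one surjections of compact Hausdorff spaces preserve dimension (\cite[Chapter 9, Proposition 2.16]{Pea}).

Let $B_0$ be the ideal of $B$ generated by the kernel of the surjection $E\to\CC(\Omega)$. Then $P=B/B_0$ is a $\CC(\Omega)$-algebra whose fibres $P_\chi$ are quotients of $A$. Moreover, $P\rtimes G$ is a $\CC(Y)$-algebra, with fibre $(\bigoplus_{\chi\in\xi}P_\chi)\rtimes G$ over an orbit $\xi$. In both algebras the fibre norms of an element are upper semicontinuous, and their maximum is its norm.

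Let $\chi\in\Omega_\beta$. Each $b\in B\cap(J_\beta)_\omega$ satisfies $eb=b$ for some $e\in E\cap(J_\beta)_\omega$. Since $\chi(e)=0$, we get $b(\chi)=0$. Thus $P_\chi$ is a quotient of $\overline B$, and the surjectivity of $\lambda_\beta$ gives $p_\beta P_\chi p_\beta=\C p_\beta$. Consequently the projections $p_\beta$ with $\chi\in\Omega_\beta$ generate an ideal $I_\chi$ of $P_\chi$ that is a finite direct sum of algebras of compact operators. This ideal contains $h_\beta(\chi)$ for those $\beta$.

The ideal of $B$ generated by $\ker\lambda_\beta$ annihilates $I_\beta$ after passing to $(A/J_\beta)_\omega$. Multiplying on the right by an approximate unit of $I_\beta$, we obtain
\begin{equation}\label{eq: fibre norm}
\|\overline{bh_\beta}\|\le\max_{\chi\in\Omega_\beta}\|(bh_\beta)(\chi)\|,\qquad b\in B.
\end{equation}

\emph{Step 2: charts.}
Let $\cL\subseteq P\rtimes G$ be a compact set of contractions and let $U\subseteq Y$ be open. A \emph{chart for $\cL$ over $U$} consists of a positive contraction $k\in P$, order zero maps $\zeta$ and $\nu$ into $P$ as in Definition \ref{def: cell}, and an order zero map $\mu$ from a finite dimensional algebra to $P\rtimes G$. In each fibre over $U$ we require, up to $\delta$, relation (a) with $t=k$ and $F=\cL$, together with
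\[
k\mu(x)=\mu(x)=\mu(1)\mu(x),\qquad wk=w\mu(1),\qquad \mu(1)wc=\mu(x_c)=wc\mu(1).
\]
Here $\|x\|\le1$, $c\in\cL$, and $x_c$ is a contraction independent of the fibre. We also require $\|((1-k)h_\beta)(\chi)\|<\delta$ whenever $\chi\in\Omega_\beta$ lies over $U$.

Every $\xi\in Y$ has a neighbourhood with a chart for $\cL$. To see this, apply Lemma \ref{lem: fibre}, with a smaller tolerance, to $D=\bigoplus_{\chi\in\xi}P_\chi$ and $I=\bigoplus_{\chi\in\xi}I_\chi$. Let $\mu$ be the inclusion of the finite dimensional algebra $p(D\rtimes G)p$, and put $x_c=pwcp$. The relations hold at $\xi$, because $w$ and $wp=wk$ almost commute with $\cL$. Now lift $k$, $\zeta$, $\nu$, and $\mu$, and use upper semicontinuity and compactness.

\emph{Step 3: cells in $P\rtimes G$.}
Suppose that we have finitely many charts $(k_\gamma,\zeta_\gamma,\nu_\gamma,\mu_\gamma)$ for $\cL$ over sets $U_\gamma$, and pairwise disjoint closed sets $Y_\gamma\subseteq U_\gamma$. Let $F'$ be a compact set that is contained in $\cL$ \emph{fibrewise}, meaning that $F'(\xi)\subseteq\cL(\xi)$ for all $\xi$. We construct a $2\delta$-cell over $F'$.

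Choose $f_\gamma,f_\gamma^+\in\CC(Y,[0,1])$ such that $f_\gamma=1$ on $Y_\gamma$ and $f_\gamma^+=1$ on an open set $O_\gamma\supseteq\operatorname{supp}f_\gamma$. Arrange that the supports of the $f_\gamma^+$ are disjoint and contained in the respective $U_\gamma$. Put
\[
t=\sum_\gamma f_\gamma k_\gamma,\qquad \zeta=\sum_\gamma f^+_\gamma\zeta_\gamma,\qquad \nu=\sum_\gamma f_\gamma^+\nu_\gamma.
\]
Each point of $\operatorname{supp}f_\gamma$ has a neighbourhood in $O_\gamma$ on which each $c\in F'$ is within $\delta$ of a single element of $\cL$. Since $\dim Y\le n$, there are finitely many functions $g_{ij},s_{ij}\in\CC(Y,[0,1])$, with $0\le i\le n$, such that:
\begin{itemize}
\item $\sum_{i,j}g_{ij}=1$ on $\bigcup_\gamma\operatorname{supp}f_\gamma$, and $s_{ij}g_{ij}=g_{ij}$;
\item $s_{ij}$ is supported in one of these neighbourhoods, contained in $O_{\gamma(i,j)}$, say;
\item for fixed $i$, the supports of the $s_{ij}$ are disjoint.
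\end{itemize}
Put
\[
\mu_i=\bigoplus_js_{ij}\mu_{\gamma(i,j)},\qquad y_i=\sum_jg_{ij}f_{\gamma(i,j)}\mu_{\gamma(i,j)}(1).
\]
At most one chart contributes in any fibre, and $\zeta=\zeta_{\gamma(i,j)}$ wherever $s_{ij}\ne0$. So the relations of Step 2 give (a)--(d) up to $2\delta$. The data of this cell are contained fibrewise in the set
\[
\cL^+=\cL\cup\bigcup_\gamma\,[0,1]\cdot\{k_\gamma,\ \zeta_\gamma(x),\ \nu_\gamma(x'),\ \mu_\gamma(x''):\ x,x',x''\text{ contractions}\}.
\]
This compact set depends only on $\cL$ and the charts, and not on the sets $Y_\gamma$.

Let $\cL_0$ be the image of $F$. For $i=0,\dots,n$ in turn, choose finitely many charts for $\cL_i$ over sets $U_{i\gamma}$ covering $Y$, and put $\cL_{i+1}=\cL_i^+$. Only then use $\dim Y\le n$ to choose closed sets $Y_{i\gamma}\subseteq U_{i\gamma}$ that are disjoint for fixed $i$ and together cover $Y$. The construction above gives a chain of $n+1$ $2\delta$-cells over $\cL_0$. Each $\chi\in\Omega_\beta$ lies over some $Y_{i\gamma}$, where $t_i=k_{i\gamma}$. As the $t_j$ commute up to $2\delta$,
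\begin{equation}\label{eq: cover}
\|((1-t_0)\cdots(1-t_n)h_\beta)(\chi)\|\le(2n+1)\delta.
\end{equation}

\emph{Step 4: lifting.}
Lift all the positive contractions and order zero maps in this chain to $B$ or $B\rtimes G$, as appropriate. Let $e$ run through a $G$-invariant quasicentral approximate unit of $B_0$. Choose continuous functions $d_1,\dots,d_{3n+3}\colon[0,1]\to[0,1]$ with $d_j(0)=1$, $d_j(1)=0$, and $d_jd_{j+1}=d_{j+1}$. In the $i$-th cell, multiply $\zeta$ and $\nu$ on both sides by $d_{3i+1}(e)^{1/2}$. Do the same to the maps $\mu_j$ with $d_{3i+2}(e)^{1/2}$, and to $t$ and the $y_j$ with $d_{3i+3}(e)^{1/2}$.

The elements $d_j(e)$ are asymptotically central in $B\rtimes G$, and $\limsup\|d_j(e)b\|$ is at most the norm of the image of $b$ in $P\rtimes G$. Because the $d_j$ are nested, the error in each of (a)--(d) is asymptotically the error for the original lifts multiplied by some $d_j(e)$. It is therefore eventually less than $3\delta$. The new maps are asymptotically of order zero, so a small perturbation gives a chain of $4\delta$-cells over $F$ in $B\rtimes G$. The images of the $t_i$ in $P$ are unchanged, so \eqref{eq: fibre norm} and \eqref{eq: cover} apply. Finally, represent this chain in $C_\omega$ by sequences of positive contractions and order zero maps, and pass to a suitable term.
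\end{proof}

The next proposition shows that whatever is not covered by cells is covered by central order zero maps on $\M_2$. The maps $\nu$ in Definition \ref{def: cell} serve to make these commute with the maps $\zeta_i'$ below.

\begin{proposition}\label{prop: stage}
There is $\ell\in\N$ with the following property. For every internal set $\bF$ there are a chain of $n+1$ cells over $\bF$, with elements $t_i$, $w_i$ and maps $\zeta_i$, and order zero maps $\zeta'_0,\dots,\zeta_n'\colon\JS\to A_\omega$ and $\varphi_1,\dots,\varphi_\ell\colon\M_2\to A_\omega$, such that:
\begin{itemize}
\item[(i)] $\zeta_i'(1)=1-w_i$, and $\zeta_i'$ takes values in the C*-algebra generated by the range of $\zeta_i$;
\item[(ii)] each $\varphi_l$ commutes with $\bF_A$ and with all the $\zeta'_i$;
\item[(iii)] $\ell\sum_it_i+\sum_l\varphi_l(1)\ge1$.
\end{itemize}
\end{proposition}
\begin{proof}
\emph{Step 1.} We find the chain, and $2(N+1)^2$ order zero maps $\theta_l\colon\M_2\to A_\omega$ commuting with $\bF_A$, such that $x=\sum_it_i$ satisfies
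\begin{equation}\label{eq: weak}
x+\sum_l\theta_l(1)\ge1.
\end{equation}
Write $\bF=\prod_\omega F_m$, fix $m$, and put $\eta=1/m$. Lemmas \ref{lem: elementary} and \ref{lem: dimnuc}(i) give order zero maps $\psi_i$ from finite dimensional algebras to $A$, and positive contractions $e_i$ in their domains, for $0\le i\le N$, with two properties. First, $\|1-\sum_i\psi_i(e_i)\|<\eta$. Second, for $c\in F_m\cap A$, both $c\psi_i(e_i)$ and $\psi_i(e_i)c$ are within $\eta^2$ of a common element $\psi_i(z)$.

Let $\beta$ run over the simple summands $\M_{k_\beta}$ of these domains. Let $e_\beta$ be the corresponding component of $e_i$, and let $s_\beta\in A$ be the image of the first diagonal matrix unit. Identify the hereditary subalgebra generated by $\psi_i(\M_{k_\beta})$ with $\M_{k_\beta}\otimes\overline{s_\beta As_\beta}$, so that $\psi_i(z)=\sum_\beta z_\beta\otimes s_\beta$. Let $D_\beta$ be the hereditary subalgebra generated by $(s_\beta-\eta)_+$. For fixed $i$ and any contractions $d_\beta\in D_\beta$,
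\begin{equation}\label{eq: central}
\Big\|\Big[c,\sum_\beta e_\beta\otimes d_\beta\Big]\Big\|\le2\eta,\qquad c\in F_m\cap A,
\end{equation}
where the sum is over the summands of the $i$-th domain. Indeed, $d_\beta=s_\beta d'=d''s_\beta$ with $\|d'\|,\|d''\|\le1/\eta$, so both products are within $\eta$ of $\sum_\beta z_\beta\otimes d_\beta$.

Let $I_\beta$ be the commutator ideal of $D_\beta$; it has no characters. Put $b_\beta=(s_\beta-2\eta)_+$, and let $X_\beta$ be the compact support of $b_\beta$ in the spectrum of $D_\beta/I_\beta$. Let $J_\beta$ be the ideal of $A$ generated by the kernel of $D_\beta\to\CC(X_\beta)$. The image of $D_\beta$ in $A/J_\beta$ is a corner isomorphic to $\CC(X_\beta)$. Apply Proposition \ref{prop: cells} with $h_\beta=(e_\beta\otimes b_\beta)^{1/2}$, omitting those $\beta$ for which $X_\beta=\emptyset$, since then $h_\beta\in J_\beta$. We get a chain of $\eta$-cells over $F_m$ such that $r=\prod_i(1-t_i)$ satisfies $\sum_\beta\|rh_\beta+J_\beta\|<\eta$.

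The element $h_\beta r^*rh_\beta$ lies in $\M_{k_\beta}\otimes\overline{b_\beta Ab_\beta}$, so its norms modulo $J_\beta$ and modulo $\M_{k_\beta}\otimes I_\beta$ agree. Hence there are positive contractions $u_\beta\in I_\beta$ with $\sum_\beta\|rh_\beta(1-1\otimes u_\beta)\|<\eta$. Put $d_\beta=b_\beta^{1/2}u_\beta b_\beta^{1/2}\in I_\beta$ and $a=\sum_\beta e_\beta\otimes d_\beta$, summing now over all $\beta$. Then
\[
0\le a\le1+\eta,\qquad \|r(1-a)\|\le(2N+4)\eta.
\]
Lemma \ref{lem: dimnuc}(ii) gives order zero maps $\theta_{\beta,j}\colon\M_2\to I_\beta$, for $1\le j\le2N+2$, with $d_\beta\le\eta+\sum_j\theta_{\beta,j}(1)$. For each pair $(i,j)$ form $\sum_\beta e_\beta\otimes\theta_{\beta,j}$, summed over the $i$-th domain.

Now pass to the ultraproduct. We obtain maps $\theta_l$ that commute with $\bF_A$, by \eqref{eq: central}, and satisfy $a\le\sum_l\theta_l(1)$. The $t_i$ commute, and $r$ and $1-a$ are orthogonal positive contractions. So $1-a\le1-r\le x$, which proves \eqref{eq: weak}.

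\emph{Step 2.} Restrict each $\zeta_i$ to a unital copy of $\JS\otimes\JS$ in its domain. Put $\zeta_i'(z)=f(\zeta_i)(z\otimes1)$, where $f(s)=(2s-1)_+$. Then (i) holds. Besides \eqref{eq: weak}, we have these relations: $0\le x\le n+1$; $x$ commutes with each $\zeta_i$; $\nu_i(e_{11})=\zeta_i(1)$; and $\zeta_i,\nu_i$ commute with $\zeta_j,\nu_j$ for $i\ne j$.

Let $D$ be the universal unital C*-algebra generated by an element $x$ and order zero maps $\zeta_i,\nu_i,\theta_l$ subject to all these relations. Let $D_0\subseteq D$ be the relative commutant of the maps $\zeta_i'$. We claim that no character $\chi$ of $D_0$ vanishes at $x$.

Suppose that $\chi(x)=0$. Since $\zeta_i(1\otimes\JS)\subseteq D_0$ and $\JS$ has no characters, $\chi(\zeta_i(1))=0$. The element $g=\prod_i(1-2\zeta_i(1))_+$ is orthogonal to each $\zeta_i'$. So $gDg\subseteq D_0$, and $\chi(g)=1$. Extend $\chi$ to a pure state of $D$, with GNS triple $(\pi,H,\xi)$. Then $\pi(gDg)$ acts irreducibly on $\overline{\pi(g)H}$ and preserves $\C\xi$. Hence $\pi(g)$ has rank one.

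If some $\pi(\zeta_i(1))$ is nonzero, choose a maximal set $I$ of indices with $\prod_{i\in I}\pi(\zeta_i(1))\ne0$. The two operators $\prod_{i\in I}\pi(\nu_i(e_{22}))$ and $\prod_{i\in I}\pi(\nu_i(e_{33}))$ are nonzero and orthogonal, and every $\pi(\zeta_j(1))$ annihilates them. Then $\pi(g)$ acts as a unit on both, which is impossible. Therefore $\pi(g)=1$ and $\dim H=1$. But then $\pi$ annihilates $x$ and all the $\theta_l(1)$, contrary to \eqref{eq: weak}. This proves the claim.

By the claim and $(*)$, no state of $D_0$ vanishes at $x$ and at $\varphi(1)$ for every order zero map $\varphi\colon\M_2\to D_0$. By compactness, $x+\sum_l\varphi_l(1)$ is invertible for finitely many such maps. Repeating these maps gives (iii), with $\ell$ depending only on $D$, hence only on $n$ and $N$. Their images in $A_\omega$ satisfy (ii), because all the generators commute with $\bF_A$.
\end{proof}

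\section{Averages of commuting order zero maps}

The maps $\varphi_l$ in Proposition \ref{prop: stage} need not commute with $\sum_it_i$. In this section we show that commutation can be recovered after averaging over many commuting copies.

Recall that $k$ commuting order zero maps on $\M_r$ define a representation of the $k$-th tensor power of the unitized cone over $\M_r$. This tensor power is the algebra of continuous functions $[0,1]^k\to\M_r^{\otimes k}$ whose value at $s$ is scalar in the $j$-th factor whenever $s_j=0$.

\begin{lemma}\label{lem: sorting}
Let $\varphi_1,\dots,\varphi_k$, with $k\ge2$, be commuting order zero maps on $\M_2$. Let $D$ be the C*-algebra they generate, and put $\rho=\frac1k\sum_j\varphi_j(1)$.
\begin{itemize}
\item[(i)] There is an order zero map $\M_2\to D$ whose value at $1$ is $\max_j\varphi_j(1)$.
\item[(ii)] There is an order zero map $\M_4\to D$ whose value at $1$ is $(\rho-\frac1k)_+$.
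\end{itemize}
\end{lemma}
\begin{proof}
Let $(u_\tau)_{\tau\in[0,1]}$ be a path of unitaries in $\M_2\otimes\M_2$ from $1$ to the flip, and put $u=u_{s_2/(s_1+s_2)}$. In the function algebra above, the formulas
\[
a\mapsto\max(s_1,s_2)\,u(a\otimes1)u^*,\qquad a\mapsto\min(s_1,s_2)\,u(1\otimes a)u^*
\]
define commuting order zero maps. Applying this exchange repeatedly gives $k$ commuting order zero maps $z_j\pi_j$ into $D$, where $z_1\ge\dots\ge z_k$ is the pointwise decreasing rearrangement of the central elements $\varphi_j(1)$. The first of these maps proves (i). Since $(\rho-\frac1k)_+\le z_2\le z_1$, the map $a\otimes b\mapsto(\rho-\frac1k)_+\pi_1(a)\pi_2(b)$ takes values in $D$. This proves (ii).
\end{proof}

Let $U$ be the universal unital C*-algebra generated by a self-adjoint contraction $x$ and an order zero map $\varphi$ on $\M_2$. In its maximal tensor power $U^{\otimes K}$, denote the copies of the generators by $x_j$ and $\varphi_j$, and put
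\[
\sigma_K=\frac1K\sum_{j=1}^Kx_j,\qquad \rho_K=\frac1K\sum_{j=1}^K\varphi_j(1).
\]

\begin{proposition}\label{prop: averages}
For every $\epsilon>0$ there are $K\ge1/\epsilon$ and an order zero map $\Phi\colon\M_2\to U^{\otimes K}$ such that $\|\Phi(1)-\rho_K\|\le\epsilon$ and $\|[\Phi(a),\sigma_K]\|\le\epsilon\|a\|$ for all $a\in\M_2$.
\end{proposition}
\begin{proof}
For $r=2,4$, let $c_r$ be the infimum of the numbers $c$ with the following property. For every $\epsilon>0$ there are $K\ge1/\epsilon$, an order zero map $\Phi\colon\M_r\to U^{\otimes K}$, and a self-adjoint $h\in U^{\otimes K}$ such that
\[
\|h\|\le c,\qquad\|\Phi(1)-\rho_K\|\le\epsilon,\qquad\|[\Phi(a),\sigma_K-h]\|\le\epsilon\|a\|.
\]
We must show that $c_2=0$. Lemma \ref{lem: sorting}(ii), with $h=\sigma_K$, gives $c_4\le1$.

Given $c>c_r$ and $k\in\N$, take $k$ tensor copies of these data, let $\epsilon\to0$, and pass to an ultraproduct. We obtain $k$ mutually commuting systems $(\sigma^{(j)},\Phi_j,h_j)$ in which $\|h_j\|\le c$ and $\sigma^{(j)}-h_j$ commutes with $\Phi_j$. Since $\|[\sigma_K,\rho_K]\|\le2/K$, the element $h_j$ commutes with $\Phi_j(1)$. The averages $\sigma=\frac1k\sum_j\sigma^{(j)}$ and $\rho=\frac1k\sum_j\Phi_j(1)$ are represented by $\sigma_{kK}$ and $\rho_{kK}$. As order zero maps on matrix algebras lift, upper bounds for $c_2$ and $c_4$ may be verified in this ultraproduct. For $r=2$ and large $k$, Lemma \ref{lem: sorting}(ii) with $h=\frac1k\sum_jh_j$ gives $c_4\le c_2$. It remains to prove that, for one fixed $k$,
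\begin{equation}\label{eq: gain}
c_2\le\Big(1-\frac1{2k}\Big)c_4.
\end{equation}

We first construct a copy of $\M_2$ that depends only slightly on each of $k$ tensor factors. The construction is in the spirit of the encodings of fermions in \cite{BK}. Fix an integer $M>64^2$, and index $k=\binom{2M}{2}$ copies of $\M_2$ by the two-element subsets of $\{1,\dots,2M\}$. Let $X,Z\in\M_2$ be anticommuting self-adjoint unitaries. Let $\gamma_v\in\M_2^{\otimes k}$ be the elementary tensor whose entry at $\{v,v'\}$ is $X$ if $v<v'$ and $Z$ if $v>v'$, and whose other entries are $1$. The $\gamma_v$ anticommute pairwise. Hence
\[
\Gamma_1=M^{-1/2}\sum_{v\le M}\gamma_v,\qquad\Gamma_2=M^{-1/2}\sum_{v>M}\gamma_v
\]
are anticommuting self-adjoint unitaries, and they generate a unital copy of $\M_2$. Each tensor factor is involved in only two of the $\gamma_v$.

Put $\mathcal M=(\M_2\otimes\M_2)^{\otimes k}$. Let $E_j$ be the trace-preserving expectation onto the subalgebra $\mathcal M_j$ in which the $j$-th copy of $\M_2\otimes\M_2$ is omitted. For $1\le j\le k$, let $\theta_j$ embed $\M_2$ as the first half of the $j$-th factor. Let $\theta_0$ embed $\M_2$ as $\CC^*(\Gamma_1,\Gamma_2)$, formed in the second halves. On the simplex $\Delta=\{\tau\in[0,1]^k:\sum_j\tau_j=1\}$ put
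\[
f_0(\tau)=k\min_i\tau_i,\qquad f_j(\tau)=\tau_j-\min_i\tau_i\quad(1\le j\le k).
\]
Apply Lemma \ref{lem: sorting}(i) to the maps $f_j\theta_j$, for $0\le j\le k$, and divide by $\max_jf_j>0$. This gives a continuous family of unital *-homomorphisms $\theta^\tau\colon\M_2\to\mathcal M$. The range of $\theta^\tau$ lies in the algebra generated by those $\theta_j$ with $f_j(\tau)>0$. In particular, it lies in $\mathcal M_j$ if $\tau_j=0$.

For each $\tau$ there is $j\ge1$ with $f_j(\tau)=0$. For this $j$ and a contraction $a$, we can write
\[
\theta^\tau(a)=a_0+a_1\Gamma_1+a_2\Gamma_2+a_3\Gamma_1\Gamma_2
\]
with contractions $a_i\in\mathcal M_j$. Since $\|\Gamma_i-E_j(\Gamma_i)\|\le2M^{-1/2}$, this element is within $8M^{-1/2}<\frac18$ of $\mathcal M_j$. So the open sets $\{\tau:\|\theta^\tau-E_j\circ\theta^\tau\|<\frac14\}$ cover $\Delta$. Let $(g_j)_{j=1}^k$ be a subordinate partition of unity.

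Now let $c>c_4$, and take $k$ commuting systems as above with $r=4$. The maps $\Phi_j$ represent the function algebra on $[0,1]^k$, in which $\rho=\frac1k\sum_js_j$. Put $\tau=s/(k\rho)$ for $s\ne0$. The function $\Phi(a)=\rho\,\theta^\tau(a)$ belongs to this algebra, and it defines an order zero map with $\Phi(1)=\rho$. Given $\epsilon>0$, let $\chi$ be a continuous function of $\rho$, with values in $[0,1]$, that vanishes near $0$ and equals $1$ for $\rho\ge\epsilon$. Put
\[
b=\frac1k\sum_j\chi g_j(\tau)h_j,\qquad b'=\int_{\mathrm U(2)}\theta^\tau(u)\,b\,\theta^\tau(u)^*\,du,\qquad h=\frac{\chi}{k}\sum_jh_j-b'.
\]
These are well defined because $\chi$ vanishes near $s=0$ and the $h_j$ commute with the scalar functions of $s$.

The element $h_j$ commutes with $\chi E_j(\theta^\tau(u))$. Computing in irreducible representations of the algebra generated by the $\Phi_j$ and $h_j$, where $s$ is scalar, we get $\|b-b'\|\le c/(2k)$ and
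\[
\|h\|\le\Big\|\frac1k\sum_j\chi(1-g_j(\tau))h_j\Big\|+\|b-b'\|\le\frac{k-1}{k}c+\frac{c}{2k}.
\]
Finally,
\[
\sigma-h=\frac1k\sum_j(\sigma^{(j)}-h_j)+b'+\frac{1-\chi}{k}\sum_jh_j.
\]
The first two terms commute with $\Phi$. The commutator of the third with $\Phi(a)$ has norm at most $2c\epsilon\|a\|$. This proves \eqref{eq: gain}.
\end{proof}

\section{Local approximation of $A\rtimes_\alpha G$}

We now show that the identity map of the crossed product is locally a sum of $d(A)+1$ order zero maps through finite dimensional algebras and a single order zero map through a $\JS$-stable algebra.

\begin{theorem}\label{thm: local}
Let $A$ be a separable unital C*-algebra of finite nuclear dimension, and let $\alpha\colon G\to\Aut(A)$ be any action of a finite group. Put $n=d(A)$ and $C=A\rtimes_\alpha G$. Then there are $C$-elementary elements $h_0,\dots,h_n\in C_\omega$ and an order zero map $\zeta\colon\JS\to C_\omega\cap C'$ such that
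\[
h_0+\dots+h_n+\zeta(1)=1.
\]
\end{theorem}
\begin{proof}
Fix $0<\epsilon<1$. For each large $r\in\N$ we will construct $C$-elementary elements $h_0^{(r)},\dots,h^{(r)}_n\in C_\omega$. We will show that $(1-\sum_ih_i^{(r)})_r\in(C_\omega)_\omega$ is within $3\epsilon$ of $\zeta(1)$, for some order zero map $\zeta\colon\JS\to(C_\omega)_\omega\cap C'$. This suffices. Indeed, after lifting $\zeta$ by the Choi--Effros theorem, a suitable term of the representing sequences satisfies any finitely many of the required relations up to $4\epsilon$. One then lets $\epsilon\to0$ and uses separability.

Let $\ell$ be as in Proposition \ref{prop: stage}, and choose $\Lambda>0$ with $e^{-\Lambda/(2\ell)}<\epsilon$. For $r\ge\Lambda$, let $K\ge r$ be given by Proposition \ref{prop: averages} for the tolerance $1/r$, and put $\lambda=\Lambda/K$.

\emph{The elementary elements.}
Start with an internal set $\bF$ such that $A\subseteq\CC^*(\bF_A)$ and $C\subseteq\CC^*(\bF)$. Apply Proposition \ref{prop: stage} a total of $rK$ times. After each of these \emph{stages}, enlarge the internal set by the data of the new cells, and by the images of the unit ball under all the new maps $\alpha_g\circ\varphi_l$, represented in $A$. Number all the cells $s=1,\dots,S$ in order of construction, with their $t_s$, $w_s$, and $\zeta'_s$. Let $\varphi_{j,l}$ be the maps of the $j$-th stage, and let $x_j$ be the sum of its elements $t_s$. By construction:
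\begin{itemize}
\item The $t_s$ and the $\zeta_s'$ commute with $C$, so they are fixed by $G$. The $t_s$ commute with each other and with all the $\zeta'_{s'}$, and distinct maps $\zeta_s'$ commute.
\item Each $\alpha_g\circ\varphi_{j,l}$ commutes with $A$ and with all the $\zeta_s'$. It also commutes with the elements $t_s$ and the maps $\alpha_{g'}\circ\varphi_{j',l'}$ of all other stages.
\item $\ell x_j+\sum_l\varphi_{j,l}(1)\ge1$.
\end{itemize}

For each $0\le i\le n$, start with $h=0$ and apply Proposition \ref{prop: absorption} to the cells $S,S-1,\dots,1$ in turn. By Lemma \ref{lem: elementary}, the result $h_i^{(r)}$ is $C$-elementary. By relation (d), the element $u=1-\sum_ih_i^{(r)}$ equals $u_1$, where
\[
u_{S+1}=1,\qquad u_s=1-w_s+w_s(1-\lambda t_s)u_{s+1}.
\]
Put $R=\prod_s(1-\lambda t_s)$ and $z=1-\prod_sw_s$. A downward induction, in the commutative algebra generated by the $t_s$ and $w_s$, gives
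\begin{equation}\label{eq: remainder}
0\le u-R\le z.
\end{equation}

\emph{The element $R$.}
Divide the stages into $r$ groups of $K$. Let $\sigma_b$ be the average of the $x_j$ in the $b$-th group, and let $R_b$ be the product of the factors of $R$ belonging to that group. Then
\begin{equation}\label{eq: exp}
0\le e^{-\Lambda\sigma_b}-R_b\le(n+1)\Lambda^2/K.
\end{equation}
For each $b$ and $l$, apply Proposition \ref{prop: averages} to the pairs $(x_j/(n+1),\varphi_{j,l})$ of the $b$-th group. This gives an order zero map $\Phi_{b,l}$ from $\M_2$ into the unital C*-algebra that they generate.

Now let $r\to\omega$, and use the same symbols for the resulting objects in $(C_\omega)_\omega$. The index $b$ now runs over $\N$. The map $\Phi_{b,l}$ commutes with $\sigma_b$, and hence with $R_b$ by \eqref{eq: exp}. It commutes with the product of the remaining factors of $R$ by construction. Moreover,
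\[
\sum_l\Phi_{b,l}(1)\ge1-\ell\sigma_b,\qquad (R-\epsilon)_+\Big(\sigma_b-\frac1{2\ell}\Big)_+=0,
\]
the second relation because $R\le e^{-\Lambda\sigma_b}$.

Let $W$ be the unital $G$-invariant C*-algebra generated by all the $\sigma_b$ and $\Phi_{b,l}$. It commutes with $A$ and with $R$. The annihilator $J$ of $(R-\epsilon)_+$ in $W$ is an invariant ideal, and $\sum_l\Phi_{b,l}(1)\ge\frac12$ in $W/J$. If $J\ne W$, Lemma \ref{lem: fixed} gives a unital *-homomorphism $\JS\to(W/J)^G$. Compose it with the equivariant map $a+J\mapsto(R-\epsilon)_+a$. The result is an order zero map $\zeta_R$ on $\JS$ with
\[
\zeta_R(1)=(R-\epsilon)_+.
\]
Its range is fixed by $G$ and commutes with $A$, so it commutes with $C$. If $J=W$, put $\zeta_R=0$.

\emph{The remainder.}
For each $r$, the element $z$ lies in the C*-algebra generated by the $\zeta_s'$. This algebra is $\JS$-stable by Lemma \ref{lem: gluing}. It commutes with $C$, the $t_s$, the $w_s$, and all the $\alpha_g\circ\varphi_{j,l}$. In $(C_\omega)_\omega$ we therefore have $z=\zeta_z(1)$ for an order zero map $\zeta_z$ on $\JS$ that commutes with $C$, $u$, $R$, and $W$. In particular, it commutes with $\zeta_R$.

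Put $v=(u-R)(z+\epsilon)^{-1}$, which is a contraction by \eqref{eq: remainder}. Then $u'=zv+(R-\epsilon)_+$ is within $2\epsilon$ of $u$. Apply Lemma \ref{lem: gluing} with
\[
W_1=\CC^*(\zeta_z(\JS)),\qquad W_2=\CC^*(\zeta_R(\JS)),\qquad D=\CC^*(1,v,W_2).
\]
It shows that the positive contraction $u'$ lies in a separable $\JS$-stable subalgebra of $(C_\omega)_\omega\cap C'$. So $u'$ is within $\epsilon$ of $\zeta(1)$ for some order zero map $\zeta$ from $\JS$ into that subalgebra, as required.
\end{proof}

\section{Permanence properties}

\begin{theorem}\label{thm: permanence}
Let $\alpha\colon G\to\Aut(A)$ be an action of a discrete group on a C*-algebra.
\begin{itemize}
\item[(i)] If $G$ is finite, $A$ is separable, and $\dn(A)<\infty$, then $\dn(A\rtimes_\alpha G)\le d(A)+2$.
\item[(ii)] If $G$ is locally finite and $A$ is arbitrary, then $\dn(A\rtimes_\alpha G)\le\dn(A)+2$.
\end{itemize}
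For finite $G$, the same bounds hold for the fixed point algebra $A^G$.
\end{theorem}
\begin{proof}
(i) Since $A\rtimes_\alpha G$ is an ideal of $\widetilde A\rtimes G$, we may assume that $A$ is unital. Let $C$, $n$, $h_i$, and $\zeta$ be as in Theorem \ref{thm: local}. By Lemma \ref{lem: elementary}, $h_ic=\varphi_i(\Psi_i(c))$ for $c\in C$, where $\varphi_i$ is a matrix cone and $\Psi_i$ is a completely positive contraction. Since $C$ is separable and nuclear, $\Psi_i$ lifts to a sequence of completely positive contractions into the finite dimensional domains.

The map $c\mapsto\zeta(1)c$ is the composition of $c\mapsto c\otimes\mathrm{id}_{(0,1]}\otimes1$ with a *-homomorphism
\[
C\otimes\CC_0(0,1]\otimes\JS\to C_\omega.
\]
By Theorem \ref{thm: quoted}(i), it is a point-norm limit of sums of two maps $\varphi\circ\psi$, where $\psi$ is a completely positive contraction into a finite dimensional algebra and $\varphi$ has order zero. Lift these order zero maps to $C$. Since $c=\sum_ih_ic+\zeta(1)c$, passing to a suitable term of the sequences approximates the identity of $C$, on any finite set, using $n+3$ order zero maps. Hence $\dn(C)\le n+2$.

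(ii) We may assume that $\dn(A)<\infty$. For a finite subgroup $H\subseteq G$, the algebra $A$ is the directed union of its separable $H$-invariant subalgebras $A_0$ with $\dn(A_0)\le\dn(A)$ (\cite[Lemma 1.3]{HW}). By (i) and passage to inductive limits, $\dn(A\rtimes H)\le\dn(A)+2$. Now take the inductive limit over $H$.

Finally, if $G$ is finite, then $A^G$ is isomorphic to a hereditary subalgebra of $A\rtimes_\alpha G$.
\end{proof}

Part (i) gives the same bound for twisted and partial actions of finite groups, whose crossed products are cross-sectional algebras of Fell bundles. For partial actions, this removes the hypothesis of finite Rokhlin dimension under which finite nuclear dimension is obtained in \cite{AGG}.

\begin{corollary}
Let $\mathcal B=(B_g)_{g\in G}$ be a separable Fell bundle over a finite group, with unit fibre $A$. Then $\dn(\CC^*(\mathcal B))\le\dn(A)+2$.
\end{corollary}
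\begin{proof}
Assume that $\dn(A)<\infty$. Let $D$ be the C*-algebra of matrices $(b_{g,h})_{g,h\in G}$ with $b_{g,h}\in B_{gh^{-1}}$. Right translation of the indices is an action of $G$, and $D^G\cong\CC^*(\mathcal B)$. The algebra $D$ is the sum of the ideals $I_g$ generated by its diagonal corners, each of which is Morita equivalent to $A$. So $D$ is an iterated extension of quotients of the $I_g$, and $\dn(D)<\infty$.

If $\CC_0(X)$ is a quotient of a hereditary subalgebra of $D$, then the $I_g$ give a finite open cover of $X$ by sets of dimension at most $\dn(A)$. Hence $d(D)\le\dn(A)$ by the sum theorem. The result follows from Theorem \ref{thm: permanence}(i).
\end{proof}

\end{document}
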